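\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\def\Q{\mathbb{Q}_p}
\def\Z{\mathbb{Z}_p}
\def\N{\mathbb{N}}
\def\PP{\mathbb{P}^1}
\def\OO{\mathcal{O}_L}
\def\cA{\mathscr{A}}
\def\cB{\mathscr{B}}
\def\cR{\mathscr{R}}
\def\GL{{\rm GL}_2(\Q)}
\def\SL{{\rm SL}_2(\Q)}
\def\LA{{\rm LA}}
\def\val{{\rm val}}
\def\Res{{\rm Res}}
\def\one{\mathbf{1}}
\def\Mh{\widehat{M}}

\title[Unitary principal series in all weights]{Unitary principal series of ${\rm GL}_2(\mathbb{Q}_p)$ and its covers, in all weights and both characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

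\begin{document}

\begin{abstract}
Berger and Breuil proved that the unitary Banach representation of $\GL$ attached to an irreducible crystalline representation is non-zero, topologically irreducible and admissible. We prove these three properties for the universal unitary completions of principal series of positive slope and arbitrary weight, under an explicit condition in the classical weights. The coefficient field may be any local field of residue characteristic $p$, so the weights at the boundary of weight space are included. The group may be any finite central extension of $\GL$ or $\SL$. The proof uses no Galois representations and works for every $p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and notation}

\subsection{Introduction}

Let $p$ be a prime and $k\geq 2$. Take a smooth unramified principal series of $\GL$ with parameters $\alpha\neq\beta$, tensor it with ${\rm Sym}^{k-2}$, and complete with respect to a finitely generated invariant lattice. If $\val(\alpha)$ and $\val(\beta)$ are positive with sum $k-1$, Berger and Breuil \cite{BB04} show that the result is non-zero, topologically irreducible and admissible. They later allowed ramification \cite{BB10}, and Pa\v{s}k\=unas treated $\alpha=\beta$ for $p>2$ \cite{Pa}. Colmez extended the theorem to locally analytic principal series \cite{Co2}; see also \cite{CD,CDP}. In these works the group is linear, the coefficients have characteristic $0$, and the proofs go through two-dimensional Galois representations.

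Principal series of positive slope also arise in two other situations. First, the eigencurve has a boundary whose residue fields are local fields of characteristic $p$ \cite{AIP,JN}. Each point of it gives a principal series over such a field. Second, there are the metaplectic groups. Their $p$-adic automorphic forms are studied in \cite{HL}, and their representations modulo $p$ in \cite{Pe,Wi1,Wi2}, the last two with a $p$-adic Shimura correspondence in view. For these groups one cannot restrict to locally algebraic representations, since a half-integral weight is not algebraic. This article treats both situations.

Let $L$ be a local field of residue characteristic $p$, and let $G$ be a finite topological central extension of $\GL$ or $\SL$. Let $\tau$ be a continuous absolutely irreducible representation, of finite dimension over $L$, of the inverse image of the diagonal torus. We assume that $\tau$ is bounded on the inverse image of the scalars. It has two invariants (\S\ref{defI}).
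\begin{itemize}
\item The \emph{weight} is a character $\chi$ of an open subgroup of $\Z^\times$. In characteristic $0$ we write $\chi(u)=u^w$ with $w\in L$.
\item The real number $\lambda>0$ is such that $\tau$ has size $\lambda^{\val(a/d)}$ above ${\rm diag}(a,d)$. In characteristic $0$ we write $\lambda=p^{-r}$ and call $r$ the \emph{slope}.
\end{itemize}
Let $I(\tau)$ be the locally analytic principal series and $\Pi(\tau)$ its universal unitary completion, in the sense of \cite{Em}. We call the weight \emph{classical} if $L$ has characteristic $0$ and $w\in\N=\{0,1,\dots\}$. The functions that are locally polynomial of degree $\leq w$ then form a subrepresentation $\pi(\tau)$ of $I(\tau)$.

\begin{main}
Suppose that $\lambda<1$ and that one of the following holds:
\begin{itemize}
\item[(a)] $L$ has characteristic $p$ and $\chi$ has infinite order;
\item[(b)] $L$ has characteristic $0$ and $w\notin\N$;
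\item[(c)] the weight is classical, $r<w+1$, and every non-zero $G$-invariant seminorm on $\pi(\tau)$ is a norm.
\end{itemize}
Then $\Pi(\tau)$ is non-zero, topologically irreducible and admissible, and $I(\tau)\to\Pi(\tau)$ is injective. In case {\rm(c)}, $\Pi(\tau)$ is also the universal unitary completion of $\pi(\tau)$.
\end{main}

The main new cases are (a), which to our knowledge is new even for $\GL$, and (b) for non-split covers. For linear groups in characteristic $0$ we obtain a new proof of results cited above.

The last condition in (c) holds if $\pi(\tau)$ is irreducible, and it is necessary for the conclusion (\S\ref{final}). The theorem of \cite{BB04} is a case of (c), with $w=k-2$ and $r=\val(\alpha)$. This includes $\alpha=p\beta$: there $k>2$, and the only proper non-zero quotient of $\pi(\tau)$ is a twist of ${\rm Sym}^{k-2}$, which has no invariant norm. On a non-split cover we do not determine which reducible $\pi(\tau)$ satisfy the condition.

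There are two corollaries: the invariant norm is unique up to equivalence (Corollary \ref{unique}), and the reduction of $\Pi(\tau)$ has finite length (Corollary \ref{length}).

We present $I(\tau)$ as the cokernel of an operator $1-U$, as in \cite{KS}. If $\Pi(\tau)$ were zero, $1-U$ would become surjective after completion. It would then be bijective, by the familiar proof of Kaplansky's direct finiteness for residually finite groups, and a short computation rules this out.

Next we attach to each $\ell\in\Pi(\tau)^*$ a pair $(f,g)$ of Laurent series. Here $f$ is an Amice transform, as in \cite{BB04}. The pair is modelled on the coordinates in a triangulated $(\varphi,\Gamma)$-module, as in \cite{Co2}, but it is defined directly. After a unipotent change of coordinates, $g$ decays exactly as fast as $f$ is allowed to grow. Determinants of such pairs are therefore bounded, and both admissibility and irreducibility come from Cramer's rule.

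\subsection{Notation}

We write $\OO$ for the ring of integers of $L$, $\varpi$ for a uniformizer and $|\cdot|$ for the absolute value. In characteristic $0$ we normalize $|p|=1/p$ and put $\theta=1/p$. In characteristic $p$ we put $\theta=|\varpi|$. The valuation of $\Q$ is $\val$, and $q=p^2$. We write $\PP$ for $\PP(\Q)$ and $\one_D$ for the characteristic function of $D$. The letter $C$ denotes constants that may change from line to line.

A unitary Banach representation with unit ball $\Theta$ is \emph{admissible} if $\Theta/\varpi$ is an admissible smooth representation. Equivalently, ${\rm Hom}(\Theta,\OO)$ is finitely generated over the noetherian ring $\OO[[K]]$, for $K$ a compact open subgroup (cf. \cite{ST2}).

\section{Formal series and locally analytic functions}

This part collects the analysis we need, in a form valid in both characteristics.

\subsection{Some spaces of functions}

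In characteristic $0$, let $\cA$ be the Tate algebra $L\langle z\rangle$ with the Gauss norm, viewed as an algebra of functions on $\Z$. In characteristic $p$, let $\cA$ be the Banach algebra of the $\phi:\Z\to L$ for which
$$\|\phi\|_{\cA}=\max\Big(\sup_x|\phi(x)|,\ \sup_{x\neq y}|\phi(x)-\phi(y)|\,\theta^{-p^{\val(x-y)}}\Big)$$
is finite. These are super-H\"older functions in the sense of \cite{BR}. Their norm is invariant under all isometries of $\Z$.

For a compactly supported function $\phi$ on $\Q$ and $h\in\mathbb{Z}$, put
$$\|\phi\|_h=\sup_{a\in\Q}\|z\mapsto\phi(a+p^hz)\|_{\cA}\in[0,\infty].$$
For $h\geq0$, let $\LA_h$ be the space of functions on $\Z$ with $\|\phi\|_h<\infty$, and let $\LA=\varinjlim\LA_h$. Let $\LA_c$ be the space of compactly supported functions on $\Q$ with $\|\phi\|_h<\infty$ for some $h$.

\begin{lemm}\label{mahler}
\begin{itemize}
\item[(i)] We have $\|\phi\|_{h+1}\leq\|\phi\|_h$, and $\LA_h\to\LA_{h+1}$ is compact.
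\item[(ii)] We have $\|\binom zj\|_h\leq\theta^{-j/p^h}$. The Mahler coefficients of $\phi\in\LA_h$ satisfy $|a_j|\leq\theta^{j/p^{h+1}-1}\|\phi\|_h$.
\item[(iii)] In characteristic $p$, if $\|\phi\|_h\leq1$ and $\sup|\phi|\leq\varepsilon\leq1$, then $\|\phi\|_{h+1}\leq\varepsilon^{1/2}$.
\end{itemize}
\end{lemm}

\begin{proof}
In characteristic $0$, (i) is standard. Part (ii) follows from Amice's theorem that the $\lfloor j/p^h\rfloor!\binom zj$ form an orthonormal basis of $\LA_h$ (see \cite{Co1}).

In characteristic $p$, (iii) follows from $\min(\varepsilon,\theta^{p^{v+1}})\leq\varepsilon^{1/2}\theta^{p^v}$, and compactness follows from (iii) and Ascoli's theorem. The $\binom zj$ with $j<p^{h+v}$ span the functions that are constant modulo $p^{h+v}$. This gives the first bound in (ii). It gives the second too, because $\phi$ is uniformly within $\theta^{p^v}\|\phi\|_h$ of such a function.
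\end{proof}

\begin{lemm}\label{char}
Let $\chi$ be a continuous character of an open subgroup of $\Z^\times$, and put $\chi_\delta(z)=\chi(1+\delta z)$. For all large $c$, the following hold.
\begin{itemize}
\item[(i)] If $\val(\delta)=c+k$ with $k\geq0$, then $\|\chi_\delta\|_\cA=1$. Moreover $\|\chi_\delta-1\|_\cA$ is at most $p^{-k}$ in characteristic $0$, and at most $\theta^{p^k}$ in characteristic $p$.
\item[(ii)] For $\ell\in\cA^*$, the function $y\mapsto\ell(\chi_{p^cy})$ lies in $\cA$ and has norm $\leq\|\ell\|$.
\item[(iii)] In characteristic $p$, if $\chi$ has infinite order, there is $\theta_1>0$ such that $|\chi(u)-1|=\theta_1^{p^{\val(u-1)}}$ for $u\in1+p^c\Z$.
\end{itemize}
\end{lemm}

\begin{proof}
In characteristic $0$, use $\chi_\delta=\sum_j\binom wj\delta^jz^j$. In characteristic $p$, the identity $\chi(u^p)-1=(\chi(u)-1)^p$ gives (iii). For $c$ large it also gives $|\chi(u)-1|\leq\theta^{p^{\val(u-1)-c+1}}$, whence (i). For (ii), write
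$$\chi_\delta(z)-\chi_{\delta'}(z)=\chi_{\delta'}(z)\Big(\chi_{\delta-\delta'}\big(\tfrac{z}{1+\delta'z}\big)-1\Big)$$
and apply (i), noting that $z\mapsto z/(1+\delta'z)$ is an isometry.
\end{proof}

\subsection{Laurent series and residues}\label{series}

We recall Colmez's dictionary between series and functions \cite{Co1,Co2}. Fix $c\geq3$, and put $\Gamma=1+p^c\Z$ and $\rho_h=\theta^{1/p^{h+c+2}}$. Let $\Lambda=\OO[[X]]$. Let $\cR^+$ and $\cR_0$ be the rings of analytic functions on $|X|<1$ and on $\rho_0\leq|X|<1$. By Lemma \ref{mahler}(ii), the Amice transform $\mu\mapsto\int(1+X)^zd\mu(z)$ identifies $\LA^*$ with $\cR^+$.

Let $y=\sum y_jX^j$ converge on some annulus $\rho'\leq|X|<1$. Put $|y|_\rho=\sup|y_j|\rho^j$ and $y^+=\sum_{j\geq0}y_jX^j$, and call $y-y^+$ the polar part. If $y\neq0$, then $\liminf_{\rho\to1}|y|_\rho>0$. If $y$ is moreover bounded, then $1/y$ is analytic and bounded on a smaller annulus, because $L$ is discretely valued. For $u\in\Gamma$, the substitution $\gamma_u:X\mapsto(1+X)^u-1$ preserves each $|\cdot|_\rho$.

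Let $\Res(y)$ be the residue of $y\,dX/(1+X)$. Put $\phi_y(x)=\Res((1+X)^xy)$ for $x\in\Z$, so that $|\phi_y(x)|\leq|y|_\rho$. The map $y\mapsto\phi_y$ kills $\cR^+$ and sends $X^{-j-1}$ to $\binom{x-1}{j}$. It therefore identifies polar parts with $\LA$, and we denote its inverse by $\phi\mapsto\phi^\flat$. By Lemma \ref{mahler}(ii), $\phi^\flat$ converges for $|X|\geq\rho_h$ if $\phi\in\LA_{h+c}$, and
\begin{equation}\label{flat}
|\phi^\flat|_\rho\leq\theta^{-2}\|\phi\|_{h+c}\qquad(\rho_h\leq\rho<1).
\end{equation}
If $f$ is the Amice transform of $\mu$, then
\begin{equation}\label{conv}
\phi_{fy}(x)=\int\phi_y(x+z)\,d\mu(z),\qquad\phi_{\gamma_uy}(x)=u^{-1}\phi_y(x/u).
\end{equation}
In particular $\mu(\phi)=\Res(f\phi^\flat)$.

\begin{lemm}\label{const}
Let $Q$ be the fraction field of $\cR_0$. Every $\Gamma$-stable $Q$-subspace of $Q^m$ has a basis in $L^m$.
\end{lemm}

\begin{proof}
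The reduced echelon basis is fixed by $\Gamma$, so it suffices to show that $Q^\Gamma=L$. Let $y\in Q^\Gamma$. Choose a point $x$ of the annulus, not a pole of $y$, such that $1+x$ is not a root of unity. Then $y-y(x)$ has infinitely many zeros on the circle through $x$, so it is zero.
\end{proof}

\section{Principal series and their completions}

In this part we define $I(\tau)$ and $\Pi(\tau)$, and prove that $\Pi(\tau)\neq0$. From now on $\lambda<1$. In characteristic $p$ we assume that $\chi$ has infinite order, and in classical weight that $r<w+1$.

\subsection{Definition of $I(\tau)$}\label{defI}

Let $d$ be the order of the kernel of the covering. Let $T$ and $G^1$ be the inverse images of the diagonal torus and of $\SL$. For $x\in T$ above ${\rm diag}(x_1,x_2)$, put $\nu(x)=x_1/x_2$.

Commutators of lifts of commuting elements are bimultiplicative and killed by $d$. It follows that $d$-th powers are central in $T$, and that $G^1$ and the centre of $G$ generate a subgroup of finite index. Since $\Q$ is uniquely divisible, it also follows that the upper and lower unipotent groups lift uniquely. We write the lifts as $N=\{n(a)\}$ and $N^-=\{n^-(a)\}$, and put $N_0=n(\Z)$. Let $G^+$ be the subgroup generated by the conjugates of $N$. It maps onto $\SL$. Fix $s,t\in G^+$ above $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and ${\rm diag}(p,p^{-1})$.

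For $u$ near $1$, let $t_u$ be the $d$-th power of any lift of ${\rm diag}(u^{1/2d},u^{-1/2d})$. Then $u\mapsto t_u$ is a continuous homomorphism to the centre of $T$, with $\nu(t_u)=u$ and $s^{-1}t_us=t_u^{-1}$.

Let $E$ be the space of $\tau$ and $m=\dim E$. The centre of $T$ acts on $E$ by scalars. We define $\chi$ and $\lambda$ by
$$\chi(u)=\tau(t_u)^2,\qquad|\det\tau(x)|=\lambda^{m\,\val(\nu(x))}\quad(x\in T).$$
The centre has finite index in $T$, so $\|\tau(x)\|\leq C\lambda^{\val(\nu(x))}$. We fix $c$ so large that $t_u$ is defined on $\Gamma$ and Lemma \ref{char} holds.

The group $G$ acts by left translation on the continuous $F:G\to E$ such that $F(gxn^-(a))=\tau(x)^{-1}F(g)$ for $x\in T$ and $a\in\Q$. We identify $F$ with the function $\phi(z)=F(n(z))$ on $\Q\subset\PP$. Then
$$(n(a)\phi)(z)=\phi(z-a),\quad(x\phi)(z)=\tau(x)\phi(z/\nu(x)),\quad(s\phi)(z)=\kappa(z)\phi(-1/z),$$
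where $\kappa(z)$ is the value of $\tau$ at a certain lift of ${\rm diag}(-z,-1/z)$. From this and $t_us=st_u^{-1}$ we get
\begin{equation}\label{kappa}
\|\kappa(z)\|\leq C\lambda^{2\val(z)},\qquad\kappa(uz)=\chi(u)\kappa(z)\quad(u\in\Gamma).
\end{equation}
Since $n^-(y)=sn(-y)s^{-1}$, we also have
\begin{equation}\label{lower}
(n^-(y)\phi)(z)=\kappa(z)\,\kappa\big(\tfrac z{1-yz}\big)^{-1}\phi\big(\tfrac z{1-yz}\big).
\end{equation}
The factor in front equals $\chi(1-yz)$ when $1-yz\in\Gamma$.

Let $A=\LA_{2c}\otimes E$, its elements being extended by zero outside $\Z$. The stabilizer $J$ of $\Z$ in $G^1$ is the product of $N_0$, a compact subgroup of $T$ and $n^-(p\Z)$. For $y\in p\Z$, (\ref{kappa}) shows that on each coset $z_0+p^{2c}\Z$ in $\Z$ the factor in (\ref{lower}) is a bounded constant matrix times $\chi\big(\frac{1-yz}{1-yz_0}\big)$. So $J$ acts on $A$ by uniformly bounded operators. We give $A$ an equivalent $J$-invariant norm with values in $|L|$, and denote its unit ball by $A^0$.

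Let $\cB$ be the set of subsets $g\Z$ of $\PP$, for $g\in G^1$. It consists of the \emph{balls} and \emph{co-balls}
$$D(a,h)=n(a)t^h\Z=a+q^h\Z,\qquad D^\infty(a,h)=n(a)t^hs\Z=\PP\setminus(a+pq^h\Z).$$
The \emph{children} of $g\Z$ are the $q$ sets $g(i+q\Z)$ with $i\in\Z$. The parents of $D^\infty(a,h)$ are the $q$ co-balls $D^\infty(a',h+1)$ with $a'\in a+pq^h\Z$. The parents of $D(a,h)$ are $D(a,h-1)$ and some co-balls.

For $D=g\Z$, let $A(D)=gA$ with the transported norm. Uniformly in $a$ and $h$,
\begin{equation}\label{normD}
C^{-1}\|\phi\|_{A(D(a,h))}\leq\lambda^{-2h}\|\phi\|_{2h+2c}\leq C\|\phi\|_{A(D(a,h))}.
\end{equation}
By Lemma \ref{mahler}(i), restriction from $A(D)$ to $A(D')$ is compact when $D'$ is a child of $D$.

For $h\geq1$, the fibres of $\PP\to\PP(\mathbb{Z}/q^h)$ form a partition $\mathscr P_h\subset\cB$. For $h$ large, a given $D\in\cB$ is the union of its descendants in $\mathscr P_h$.

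\begin{defi}
We put $I=I(\tau)=\sum_{D\in\cB}A(D)=\varinjlim_h\bigoplus_{D\in\mathscr P_h}A(D)$.
\end{defi}

This is the $G^1$-span of $\LA_c\otimes E$, so it is stable under $G=TG^1$. Orbit maps are continuous, since they are continuous for uniform convergence and the transition maps are compact. In characteristic $0$, $I$ is the usual locally analytic induction. In classical weight, (\ref{kappa}) shows that $\pi=\pi(\tau)$ is $G$-stable.

\subsection{Closed subrepresentations of $I(\tau)$}

Here we extend an irreducibility theorem of Schneider and Teitelbaum \cite{ST1}. Step 3 below is their argument.

\begin{prop}\label{irrI}
Let $W\neq0$ be a closed $G$-stable subspace of $I$. If the weight is classical, then $W\cap\pi\neq0$. Otherwise $W=I$.
\end{prop}

\begin{proof}
Put $\nabla=n(-1)-1$. For $F\in I$ and $k\geq1$, put
$$b_j=\sup_{p^{1-k}\Z}|\nabla^jF|,\qquad R_k(F)=\limsup_j b_j^{1/j}.$$
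Then $R_k(F)$ increases with $k$, and $R_k(F)<1$ by Lemma \ref{mahler}(ii).

\emph{Step 1. If $R_k(F)=0$ for all $k$ and all $F\in W$, then the weight is classical and $W\subset\pi$.}

In characteristic $p$, the hypothesis gives $|F(x)-F(y)|=O(\eta^{p^{\val(x-y)}})$ on compact sets, for every $\eta>0$. The same holds for $sF$. Choose $F$ and $z\neq0$ with $sF(z)\neq0$. From $sF(uz)=\chi(u)\kappa(z)F(-1/uz)$ we get $|\chi(u)-1|=O(\eta^{p^{\val(u-1)}})$ for every $\eta>0$. This contradicts Lemma \ref{char}(iii).

In characteristic $0$, the hypothesis says that $F$ and $sF$ agree locally with entire functions. Near $z_0\neq0$ we thus have $sF(z)=F_1(z)=(z/z_0)^w\kappa(z_0)F_2(-1/z)$ with $F_1,F_2$ entire. If $F_1\neq0$, then $zy'=wy$ has a non-zero meromorphic solution on $\mathbb{G}_m$. Such a solution has no zero or pole, so it is a monomial and $w\in\mathbb{Z}$. Comparing Laurent expansions shows that $w\in\N$ and that $F_1$ is a polynomial of degree $\leq w$. Hence $sF\in\pi$.

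\emph{Step 2. If $R_k(F)>0$ for some $k$ and some $F\in W$, then $W$ contains a non-zero function with compact support in $\Q$.}

Choose $0<\varepsilon<R_k(F)$; this inequality persists when $k$ grows. The restriction of $F$ to the complement of $p^{1-k}\Z$ is $s\psi$, with $\psi$ supported in $p^k\Z$. For $k$ large we have $\|\psi\|_k<\infty$. Also $\nabla^js\psi=s(n^-(1)-1)^j\psi$. We claim that, for $k$ large,
$$\|(n^-(1)-1)^j\psi\|_{k+1}=O(\varepsilon^j).$$
In characteristic $0$, the operator $n^-(1)-1$ has norm $\leq p^{c-k}$ for $\|\cdot\|_k$, by (\ref{lower}). In characteristic $p$, the group $n^-(\Z)$ acts isometrically, and
$$\sup|(n^-(1)-1)^{p^i}\psi|=\sup|(n^-(p^i)-1)\psi|\leq\theta^{p^{i+k-c}}\|\psi\|_k.$$
Taking $p^i\leq j<p^{i+1}$ and applying Lemma \ref{mahler}(iii) gives the claim.

Fix such a $k$, and choose $\varepsilon<\rho'<R_k(F)<\rho<1$. There are arbitrarily large $j_0$ with $b_{j_0}\geq\rho'^{j_0}$. For each, let $j\geq j_0$ maximize $b_j\rho^{-j}$. Then $b_j\geq\rho'^j$, and $b_{j+i}\leq\rho^ib_j$ for all $i\geq0$. Rescale $\nabla^jF$ to have supremum $1$ on $p^{1-k}\Z$. Outside this set, the resulting functions tend to $0$ in $I$. On each coset of $\Z$ inside it, their Mahler coefficients are bounded by $\rho^i$. By Lemma \ref{mahler}, a subsequence converges in $I$, and the limit is as required.

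\emph{Step 3. In that case $W$ contains a non-zero locally constant function supported in $\Z$. In characteristic $p$ it can be taken constant on $\Z$.}

Applying a power of $t$ shows that $V=W\cap(\LA\otimes E)$ is non-zero. Its annihilator $V^\perp\subset\cR^+\otimes E^*$ is stable under $L[X]$ and $\Gamma$. Let $S$ be the set of common zeros of the determinants of $m$ elements of $V^\perp$. If $S$ were empty, $V^\perp$ would be dense in the $E^*$-valued analytic functions on every closed disc of radius $<1$. The formula $\mu(\phi)=\Res(f\phi^\flat)$ would then give $V=0$.

So $S$ is non-empty and $\Gamma$-stable. Either it is the whole disc or it meets each circle in a finite set. Hence it contains $\zeta-1$ for a root of unity $\zeta$ of $p$-power order, and $\zeta=1$ in characteristic $p$. Then $V^\perp$ kills $z\mapsto\zeta^ze$ for some non-zero $e\in E\otimes L(\zeta)$. By Hahn--Banach, the coordinates of this function in a basis of $L(\zeta)$ lie in $V$.

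\emph{Step 4.} This finishes the classical case. Otherwise, consider the $T$-stable subspace $E_0=\{e\in E:\LA_c\cdot e\subset W\}$. It suffices to show that $E_0\neq0$, since then $E_0=E$ and $W=I$.

In characteristic $p$ we have $e\one_{\Z}\in W$ with $e\neq0$. Applying $N$ and the centre of $T$ gives $e\one_D\in W$ for every ball $D$. Locally constant functions are dense in $\LA$, because they include the $\binom zj$. So $e\in E_0$.

In characteristic $0$, let $F$ be the function from Step 3. Differentiating (\ref{lower}) gives the operator $z^2\frac d{dz}-wz$, which sends $z^jF$ to $(j-w)z^{j+1}F$. So all the $z^jF$ lie in $W$. Polynomials are dense in $\LA$, so $\LA\cdot F\subset W$. The values of $F$ therefore lie in $E_0$.
\end{proof}

\subsection{Definition of $\Pi(\tau)$}

Let $M=\bigoplus_{D\in\cB}A(D)$ with the maximum norm, and let $\Mh$ be its completion. Let $U$ send $\phi\in A(D)$ to the family of its restrictions to the children of $D$. It is bounded, commutes with $G^1$, and is compact on each $A(D)$. Summation is a surjection $\Sigma:M\to I$. Its kernel is $(1-U)M$, since modulo $(1-U)M$ any element can be moved to a single partition $\mathscr P_h$.

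\begin{defi}
We let $\Pi=\Pi(\tau)$ be the quotient of $\Mh$ by the closure of $(1-U)\Mh$. We write $\Sigma:\Mh\to\Pi$ for the quotient map and $\Theta$ for the unit ball of $\Pi$.
\end{defi}

The seminorm induced on $I$ is continuous. It dominates every continuous $G^1$-invariant seminorm, since such a seminorm is bounded on $A^0$. In particular each $g\in G$ acts continuously on $\Pi$. The centre of $G$ acts by units and generates with $G^1$ a subgroup of finite index, so $G$ preserves an equivalent norm. Thus $\Pi$ is the universal unitary completion of $I$. By (\ref{normD}),
\begin{equation}\label{basic}
\|\phi\|_\Pi\leq C\lambda^{-h}\|\phi\|_h\qquad(\phi\in\LA_c\otimes E,\ h\in\mathbb{Z}).
\end{equation}

The next lemma is a form of the theorem of Amice--V\'elu and Vishik (compare \cite{Em}).

\begin{lemm}\label{alg}
In classical weight, $\Pi$ is the universal unitary completion of $\pi$.
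\end{lemm}

\begin{proof}
Let $\Mh_\pi\subset\Mh$ be the completed sum of the finite-dimensional spaces $A(D)\cap\pi$. As above, the universal unitary completion of $\pi$ is the Hausdorff cokernel of $1-U$ on $\Mh_\pi$. By Taylor's formula and (\ref{normD}), $U^h$ has norm $\leq Cq^{-h(w+1-r)}$ on $\Mh/\Mh_\pi$. So $1-U$ is invertible on this quotient. By the snake lemma and the open mapping theorem, the cokernels of $1-U$ on $\Mh_\pi$ and $\Mh$ are topologically isomorphic.
\end{proof}

\subsection{Non-vanishing}

We show that $1-U$ cannot have dense image.

\begin{lemm}\label{bij}
If $\Pi=0$, then $1-U$ is bijective on $\Mh$.
\end{lemm}

\begin{proof}
The image of $1-U$ is dense and $UA^0$ is relatively compact. Write $\phi=(1-U)\phi+U\phi$. We find $C$ such that each $\phi\in A^0$ is within $|\varpi|$ of some $(1-U)y$ with $\|y\|\leq C$. By equivariance, the same holds for every element of the unit ball of $\Mh$. Iterating shows that $1-U$ is surjective.

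Let $\Delta$ be a torsion-free cocompact lattice in $\SL$. It is a free group \cite[II.1.5]{Se}, so it lifts to $G^1$. It acts freely on $\cB$ with finitely many orbits. Thus $\Mh=c_0(\Delta,V)$, where $V$ is a finite sum of spaces $A(D)$. Since $U$ is compact on $V$, there is an orthogonal decomposition $V=V_1\oplus V_2$ with $\dim V_1<\infty$ and $\|U|_{V_2}\|<1$.

Write $1-U$ as a matrix $(P_{ij})$ on $c_0(\Delta,V_1)\oplus c_0(\Delta,V_2)$. Then $P_{22}$ is invertible. So $1-U$ is surjective, or injective, exactly when $P=P_{11}-P_{12}P_{22}^{-1}P_{21}$ is.

Now $P$ is a surjective endomorphism of a finite free module over the convolution algebra $c_0(\Delta,L)$, so $PP'=1$ for some $P'$. For each finite quotient $\overline\Delta$, it follows that $P'P=1$ over $L[\overline\Delta]$. These quotients detect every non-zero $x\in c_0(\Delta,L)$: by residual finiteness, one of them separates the finitely many points where $|x|$ is maximal. Hence $P'P=1$.
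\end{proof}

\begin{lemm}\label{germ}
There is an integer $k_1$ with the following property. Let $\phi\in A$ be such that $s\phi$ is locally constant on $\Q$. Then on $q^{k_1}\Z$, the function $\phi$ has the form $z^we$ with $e\in E$ if the weight is classical, and vanishes otherwise.
\end{lemm}

\begin{proof}
By (\ref{kappa}), for each $z\neq0$ we have $\phi(uz)=\chi(u)\phi(z)$ when $u$ is close enough to $1$. In characteristic $0$ this gives $z\phi'=w\phi$, and $\phi$ is a power series on $q^c\Z$; take $k_1=c$. In characteristic $p$, Lemma \ref{char}(iii) gives $\theta_1^{p^k}|\phi(z)|\leq\|\phi\|_{2c}\,\theta^{p^{k+\val(z)-2c}}$ for all large $k$. If $\phi(z)\neq0$, then $\theta_1\leq\theta^{p^{\val(z)-2c}}$, which bounds $\val(z)$.
\end{proof}

\begin{theo}\label{nonzero}
The space $\Pi$ is non-zero.
\end{theo}

\begin{proof}
Suppose not. Fix $e\neq0$ in $E$, and let $x=e\one_{\Z}\in A(\Z)\subset\Mh$. By Lemma \ref{bij} there is a unique $y=(y_D)\in\Mh$ with $y=x+Uy$. By uniqueness, $y$ is fixed by $N_0$. So each $y_D$ is locally constant on $\Q$.

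Let $D=D^\infty(a,h)$, and write $y_D=n(a)t^hs\phi$ with $\phi\in A$. We claim that $\phi$ vanishes on $q^{k_1}\Z$. By Lemma \ref{germ} we may assume that the weight is classical and that $\phi=z^we'$ there. Near $\infty$ we then have $y_D(z)=\kappa(z)z^{-w}v_D$, where
$$v_D=(-q^h)^w\tau(s^{-1}t^hs)e',\qquad|v_D|\leq Cq^{-h(w-r)}\|y\|.$$
The equation $y=x+Uy$ says that $v_D$ is the sum of the $v_{D'}$ over the parents $D'$ of $D$. If $h\geq0$, these parents are $N_0$-translates of one another, so the $v_{D'}$ are equal. Hence $v_D=q^kv_{D^\infty(a,h+k)}$ for all $k$. The right side tends to $0$ because $r<w+1$. So $v_D=0$ for $h\geq0$, and then for all $h$. This proves the claim.

Thus, for every co-ball $D$, the function $y_D$ vanishes on the descendant of $D$ of generation $k_1$ that contains $\infty$. The ancestors of a co-ball are co-balls, so $y_D=(U^{k_1}y)_D=0$ for every co-ball $D$.

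For $z\in\Q$, the sequence $h\mapsto y_{D(z,h)}(z)$ is therefore constant, except for a jump by $e\one_{\Z}(z)$ between $h=-1$ and $h=0$. By (\ref{normD}) it tends to $0$ as $h\to+\infty$. So $y_{D(0,h)}=-e\one_{\Z}$ for all $h<0$. As $h\to-\infty$, the quantity $\|\one_{\Z}\|_{2h+2c}$ becomes infinite in characteristic $0$ and grows doubly exponentially in characteristic $p$. By (\ref{normD}), this contradicts $y\in\Mh$.
\end{proof}

\section{Bounded linear forms and Laurent series}

This part completes the proof of the theorem. We assume that (a), (b) or (c) holds.

\subsection{From linear forms to series}

We attach two series to each $\ell\in\Pi^*$. The space $\Pi^*$ is a $\Lambda$-module through $X\ell=\ell\circ\nabla$, where $\nabla=n(-1)-1$. Let $f=f(\ell)\in\cR^+\otimes E^*$ be the Amice transform of the restriction of $\ell$ to $\LA\otimes E$, viewed as a row vector. By (\ref{basic}) and Lemma \ref{mahler}(ii), its coefficients of index $<p^i$ are bounded by $C\lambda^{-i}\|\ell\|$. Hence
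\begin{equation}\label{fbound}
|f|_{\rho_h}\leq C\lambda^{-h}\|\ell\|\qquad(h\geq0).
\end{equation}
Define series with values in ${\rm End}(E)$ by
$$\kappa_i=(\kappa\one_{p^i\Z^\times})^\flat,\qquad K_h=\sum_{0\leq i<h}\kappa_i.$$
By (\ref{flat}) and (\ref{kappa}), $|\kappa_i|_\rho\leq C\lambda^{2i}$ for $\rho_i\leq\rho<1$. For $x\in\Q$, put
$$\xi_{h,x}(z)=\kappa(z+x)\one_{\val(z+x)<h}.$$
For $e\in E$, the function $\xi_{h,x}e=n(-x)s(e\one_{p^{1-h}\Z})$ lies in $I$. Define $\Phi_h:\Z\to E^*$ by $\Phi_h(x)e=\ell(\xi_{h,x}e)$.

\begin{prop}\label{gprop}
There is a unique $g=g(\ell)\in\cR_0\otimes E^*$ such that $|g+fK_h|_{\rho_h}\to0$. It has the following properties.
\begin{itemize}
\item[(i)] The polar part of $g+fK_h$ is $\Phi_h^\flat$, and $|g+fK_h|_{\rho_h}\leq C\lambda^h\|\ell\|$.
\item[(ii)] The map $\ell\mapsto(f,g)$ is $\Lambda$-linear.
\item[(iii)] For $u\in\Gamma$, put $\ell_u=\tau(t_u)\,\ell\circ t_u^{-1}$. There is a matrix $B_u$ over $\Lambda[1/\varpi]$, independent of $\ell$, such that
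$$f(\ell_u)=\gamma_uf(\ell),\qquad g(\ell_u)=u\chi(u)\gamma_ug(\ell)+f(\ell_u)B_u.$$
\end{itemize}
\end{prop}

\begin{proof}
Uniqueness holds because the norms of a non-zero element of $\cR_0$ do not tend to $0$.

For $\delta\in p^{h+c}\Z$, (\ref{kappa}) gives $\xi_{h,x+\delta}e=n(-x)s\big(\chi(1-\delta z)e\one_{p^{1-h}\Z}\big)$. By (\ref{basic}), the linear form on $\cA$ given by $\psi\mapsto\ell\big(n(-x)s(\psi(p^{h-1}z)e)\big)$ has norm $\leq C\lambda^h\|\ell\|\,|e|$. Lemma \ref{char}(ii) then gives $\|\Phi_h\|_{h+c}\leq C\lambda^h\|\ell\|$. By (\ref{flat}), $|\Phi_h^\flat|_{\rho_h}\leq C\lambda^h\|\ell\|$.

By (\ref{conv}), the polar part of $f\kappa_i$ is $\Phi_{i+1}^\flat-\Phi_i^\flat$. By (\ref{fbound}), $|(f\kappa_i)^+|_\rho\leq C\lambda^i\|\ell\|$ for $\rho\leq\rho_i$. So we may put $g=\Phi_0^\flat-\sum_{i\geq0}(f\kappa_i)^+$. Then
$$g+fK_h=\Phi_h^\flat-\sum_{i\geq h}(f\kappa_i)^+,$$
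which proves existence and (i). Part (ii) is clear for $f$, and follows for $g$ by uniqueness.

We have $\ell_u(\phi)=\ell(\phi(uz))$, whence the formula for $f(\ell_u)$. By (\ref{conv}) and (\ref{kappa}), $u\chi(u)\gamma_u\kappa_i-\kappa_i$ has no polar part. It is thus a power series with coefficients bounded by $C\lambda^{2i}$. Let $B_u$ be the sum of these series. Then $u\chi(u)\gamma_uK_h=K_h+B_u+O(\lambda^{2h})$. Apply $u\chi(u)\gamma_u$ to $g+fK_h$, and use (\ref{fbound}) and uniqueness. This gives (iii).
\end{proof}

We put
$$\mathcal N_h(\ell)=\max\big(\lambda^h|f|_{\rho_h},\ \lambda^{-h}|g+fK_h|_{\rho_h}\big),$$
so that $\mathcal N_h(\ell)\leq C\|\ell\|$ for all $h\geq0$.

\subsection{A determinant}\label{determinant}

Fix a non-zero $G$-stable subspace $Y\subset\Pi^*$. We show that $2m$ elements of $Y$ suffice to express all the pairs $(f,g)$, with bounded coefficients.

\begin{lemm}\label{sep}
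No non-zero element of $I$ is killed by $Y$. In particular, $I\to\Pi$ is injective.
\end{lemm}

\begin{proof}
The elements killed by $Y$ form a proper closed $G$-stable subspace $W$. By Proposition \ref{irrI}, it suffices to show that $W\cap\pi=0$ in classical weight. Consider the seminorm $\sup|\ell(gv)|$ on $\pi$, where $g$ runs through $G$ and $\ell$ through the unit ball of $Y$. It is $G$-invariant with kernel $W\cap\pi$, and it is non-zero by Lemma \ref{alg}. By (c) it is a norm. For the last assertion take $Y=\Pi^*$, which is non-zero by Theorem \ref{nonzero}.
\end{proof}

\begin{prop}\label{span}
The rows $(f(\ell),g(\ell))$, for $\ell\in Y$, span $Q^{2m}$.
\end{prop}

\begin{proof}
Suppose not. Then the space $\mathcal S$ of the $(a,b)\in(Q\otimes E)^2$ with $f(\ell)a+g(\ell)b=0$ for all $\ell\in Y$ is non-zero. In each case below we find a non-zero element of $I$ killed by $Y$, contrary to Lemma \ref{sep}.

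Suppose that $b=0$ throughout $\mathcal S$. After scaling by an element of $Q$, we may take $a\in\cR_0\otimes E$ with non-zero polar part. Then $\ell(\phi_a)=\Res(fa)=0$ for all $\ell\in Y$.

Otherwise the second projection of $\mathcal S$ is non-zero. It is $\Gamma$-stable: by Proposition \ref{gprop}(iii), $(a,b)\in\mathcal S$ implies $(u\chi(u)\gamma_ua-B_u\gamma_ub,\ \gamma_ub)\in\mathcal S$. By Lemma \ref{const}, $\mathcal S$ contains a pair $(a,e)$ with $0\neq e\in E$.

If $a$ has a pole at a point $x$ of the annulus, let $e'\in E\otimes L(x)$ be its leading coefficient there. Then $f(\ell)(x)e'=0$ for all $\ell\in Y$. So $Y$ kills the coordinates over $L$ of the function $(1+x)^ze'\one_{\Z}$.

If $a$ has no pole, then $a\in\cR_0\otimes E$. By Proposition \ref{gprop}(i),
$$\ell(\phi_a+\xi_{0,0}e)=\Res(fa+ge)=0\qquad(\ell\in Y).$$
The function $\phi_a+\xi_{0,0}e$ is non-zero outside $\Z$.
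\end{proof}

\begin{coro}\label{cramer}
There are $\ell_1,\dots,\ell_{2m}\in Y$, an integer $h_0$, and $\Lambda$-linear maps $x_1,\dots,x_{2m}$ from $\Pi^*$ to the analytic functions on $\rho_{h_0}\leq|X|<1$, such that for all $\ell\in\Pi^*$:
\begin{itemize}
\item[(i)] $x_i(\ell_j)$ is $1$ if $i=j$, and $0$ otherwise;
\item[(ii)] $|x_i(\ell)|_\rho\leq C\|\ell\|$ for $\rho_{h_0}\leq\rho<1$;
\item[(iii)] $\mathcal N_h(\ell)\leq C\max_i|x_i(\ell)|_{\rho_h}$ for $h\geq h_0$.
\end{itemize}
\end{coro}

\begin{proof}
The determinant of $2m$ rows $(f,g)$ equals that of the rows $(f,g+fK_h)$. At radius $\rho_h$, the first $m$ columns of the latter matrix are $O(\lambda^{-h})$ and the last $m$ are $O(\lambda^h)$. So the determinant is bounded at every $\rho_h$, hence on the whole annulus, by $C$ times the product of the norms of the linear forms.

By Proposition \ref{span}, choose $\ell_i\in Y$ whose rows have non-zero determinant. The inverse of this determinant is analytic and bounded on some annulus $\rho_{h_0}\leq|X|<1$. Define the $x_i$ by $(f,g)(\ell)=\sum_ix_i(\ell)\,(f,g)(\ell_i)$. Then (i) is clear, (ii) is Cramer's rule, and (iii) follows from $\mathcal N_h(\ell_i)\leq C$.
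\end{proof}

\subsection{Two lemmas}

The first lemma says that the $\mathcal N_h(\ell)$ control $\ell$ on vectors that have been contracted into $\Z$. The second excludes invariant vectors.

\begin{lemm}\label{local}
Let $v\in\Pi$, $\eta>0$ and $h_1\geq0$. There are $C_v$ and $k_0$ such that, for all $\ell\in\Pi^*$, $a\in\Z$ and $k\geq k_0$,
$$|\ell(n(a)t^kv)|\leq\max\Big(\eta\|\ell\|,\ C_v\sup_{h\geq h_1}\mathcal N_h(\ell)\Big).$$
\end{lemm}

\begin{proof}
By the Bruhat decomposition, the span of $\LA_c\otimes E$ and the $\xi_{0,x}e$ contains all $G$-translates of locally constant functions with compact support. These translates span a dense subspace of $\Pi$, by Lemma \ref{sep} applied to their annihilator. So it suffices to treat these two kinds of vectors, with $\eta=0$.

Let $v\in\LA_c\otimes E$, with $\|v\|_{b+c}<\infty$. For $k$ large, $\phi=n(a)t^kv$ is supported in $\Z$ and $\|\phi\|_{2k+b+c}\leq C_v\lambda^{2k}$. By (\ref{flat}), $|\ell(\phi)|=|\Res(f\phi^\flat)|\leq C_v\mathcal N_{2k+b}(\ell)$.

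Let $v=\xi_{0,x}e$. Then $n(a)t^kv=\xi_{2k,\,q^kx-a}\,\tau(s^{-1}t^ks)e$, and $q^kx-a\in\Z$ for $k$ large. We have $\|\tau(s^{-1}t^ks)\|\leq C\lambda^{-2k}$. We also have $\sup|\Phi_{2k}|\leq\lambda^{2k}\mathcal N_{2k}(\ell)$, by Proposition \ref{gprop}(i).
\end{proof}

Let $H\subset\cB$ consist of the $D(a,k)$ and the $D^\infty(a,k)$ with $a\in\Z$ and $k\geq0$. Equivalently, $D\in H$ when $D$ or its complement is contained in $\Z$. For every $D\in\cB$, one of $D$ and $s^{-1}D$ lies in $H$. Moreover $t^kD\in H$ and $t^{-k}D\notin H$ for $k$ large.

\begin{lemm}\label{noinv}
The sequence $0\to\Mh\xrightarrow{1-U}\Mh\to\Pi\to0$ is exact, and $\Pi^{G^+}=0$.
\end{lemm}

\begin{proof}
Let $P_H$ be the projection of $\Mh$ onto the components in $H$, and put $\partial=\Sigma\circ(P_HU-UP_H)$. Only finitely many pairs (parent, child) have exactly one member in $H$. They are the pairs whose child is $\Z$, and the pairs formed by some $D^\infty(a,0)$, $a\in\Z$, and one of its children outside $\Z$. These last children $D_1,\dots,D_p$ partition $\PP\setminus\Z$. So $\partial$ is a compact map from $\Mh$ to $V=A\oplus\bigoplus_jA(D_j)\subset I$, and the $A$-component of $\partial y$ is $(Uy)_{\Z}$. Since $\Sigma(1-U)=0$, we have in $\Pi$
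\begin{equation}\label{cut}
\partial y=-\Sigma P_H(1-U)y.
\end{equation}

By Lemma \ref{sep}, $V\to\Pi$ is injective, so it is a homeomorphism on compact sets. By (\ref{cut}), there is then $0<\varepsilon<1$ such that $\|y\|\leq1$ and $\|(1-U)y\|\leq\varepsilon$ imply $\|(Uy)_{\Z}\|<1$. By equivariance they imply $\|Uy\|<1$, hence $\|y\|<1$. So $\|y\|\leq C\|(1-U)y\|$ for all $y$, which gives exactness.

Let $v=\Sigma y$ be fixed by $G^+$. Then $t^ky-t^{-k}y=(1-U)y_k$ with $(y_k)$ bounded. As $k\to\infty$, we have $(1-P_H)t^ky\to0$ and $P_Ht^{-k}y\to0$. By (\ref{cut}), $-\partial y_k\to v$ in $\Pi$. Since $\partial$ is compact, $v$ lies in $V\subset I$. Being fixed by $N$, it is a constant function, with value $e$ say. Being fixed by $t$, it satisfies $e=\tau(t^k)e$, which tends to $0$. So $v=0$.
\end{proof}

\subsection{Irreducibility and admissibility}\label{final}

We can now finish. As in \cite{BB04}, admissibility is reduced to $N_0$ by covering $\PP$ with $\Z$ and $s\Z$.

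\begin{theo}\label{adm}
The representation $\Pi$ is admissible, even as a representation of $G^1$.
\end{theo}

\begin{proof}
Let $\overline A(D)$ be the image in $\Theta/\varpi$ of the unit ball of $A(D)$. It is finite, since $U$ is compact on $A(D)$. Put $Z^+=\sum_{D\in H}\overline A(D)$. This space is stable under $J$, and $\Theta/\varpi=Z^++sZ^+$. Sums and quotients of admissible smooth representations are admissible. So it suffices to show that the dual of $Z^+$ is finitely generated over $\Lambda$.

Apply Corollary \ref{cramer} with $Y=\Pi^*$. Let $\Theta^d$ be the unit ball of $\Pi^*$. Let $\Theta^d_\varepsilon$ be the submodule of the $\ell$ with $|x_i(\ell)|_\rho\leq\varepsilon$ for all $i$ and all $\rho_{h_0+1}\leq\rho<1$.

Choose finitely many $v\in A^0$ that generate $\overline A(\Z)$, and apply Lemma \ref{local} to these $v$ and to the $sv$. With Corollary \ref{cramer}(iii), we find $\varepsilon$ and $k_0$ such that $\Theta^d_\varepsilon$ kills $\overline A(D(a,k))$ and $\overline A(D^\infty(a,k))$ for $a\in\Z$ and $k\geq k_0$. These spaces span an $N_0$-stable subspace of finite codimension in $Z^+$. Its dual is a quotient of $\Theta^d/\Theta^d_\varepsilon$.

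It remains to show that $\Theta^d/\Theta^d_\varepsilon$ is finitely generated. Let $\mathcal M$ be the $\Lambda$-module of series bounded on $\rho_{h_0}\leq|X|<1$ by the constant $C$ of Corollary \ref{cramer}(ii). Let $\mathcal M_\varepsilon\subset\mathcal M$ consist of those bounded by $\varepsilon$ on $\rho_{h_0+1}\leq|X|<1$. The $x_i$ embed $\Theta^d/\Theta^d_\varepsilon$ in $(\mathcal M/\mathcal M_\varepsilon)^{2m}$. On the smaller annulus, the term of degree $-j$ of an element of $\mathcal M$ has norm $\leq C(\rho_{h_0}/\rho_{h_0+1})^j$. So $\mathcal M/\mathcal M_\varepsilon$ is a subquotient of $(\varpi X)^{-j}\Lambda$ for $j$ large. As $\Lambda$ is noetherian, we are done.
\end{proof}

\begin{theo}\label{irr}
The representation $\Pi$ is topologically irreducible.
\end{theo}

\begin{proof}
Let $\Pi_1$ be a proper closed $G$-stable subspace, and $\Theta_1=\Theta\cap\Pi_1$. Apply Corollary \ref{cramer} with $Y=\Pi_1^\perp$. For $\ell\in\Theta^d$ and $j\geq0$, put
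$$\ell^{(j)}=X^j\ell-\sum_i\big(X^jx_i(\ell)\big)^+\ell_i.$$
The power series $(X^jx_i(\ell))^+$ have uniformly bounded coefficients. So $\|\ell^{(j)}\|\leq C$ uniformly in $\ell$ and $j$, and $\ell^{(j)}=X^j\ell$ on $\Pi_1$. Moreover $x_i(\ell^{(j)})$ is the polar part of $X^jx_i(\ell)$, which is bounded by $C\rho_{h_0}^j$. Hence $\mathcal N_h(\ell^{(j)})\leq C\rho_{h_0}^j$ for all $h\geq h_0$.

Let $v\in\Theta_1$. By Lemma \ref{local}, there are $j=p^i$ and $k_0$ such that
$$|\ell(\nabla^jt^kv)|=|\ell^{(j)}(t^kv)|<1\qquad(\ell\in\Theta^d,\ k\geq k_0).$$
Modulo $\varpi$ we have $\nabla^j=n(-p^i)-1$. So $n(p^iq^{-k})$ fixes $v$ modulo $\varpi$ for all $k\geq k_0$. These elements generate a dense subgroup of $N$. Thus $N$ acts trivially on $\Theta_1/\varpi$.

Every element of $N$ is a $p^i$-th power for every $i$, so $N$ acts trivially on $\Theta_1$. The same holds for its conjugates. By Lemma \ref{noinv}, $\Pi_1=0$.
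\end{proof}

Theorems \ref{nonzero}, \ref{adm} and \ref{irr}, with Lemmas \ref{alg} and \ref{sep}, give the theorem of the introduction. The first corollary extends the commensurability of lattices proved in \cite{BB04}, by the same argument.

\begin{coro}\label{unique}
Every non-zero continuous $G$-invariant seminorm on $I$ is equivalent to the norm of $\Pi$. In classical weight, so is every non-zero $G$-invariant seminorm on $\pi$.
\end{coro}

\begin{proof}
Let $\Pi'$ be the completion. The map $\Pi\to\Pi'$ has dense image. So $\Pi'^*$ is a non-zero $G$-stable $\OO[[K]][1/\varpi]$-submodule of $\Pi^*$, for $K$ compact open in $G$. By admissibility it is finitely generated, hence weakly closed. By irreducibility it is all of $\Pi^*$. The open mapping theorem shows that the dual norms are equivalent, so the norms are too.
\end{proof}

This proof uses only the conclusions of the theorem. The last condition in (c) is therefore necessary for them.

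\begin{coro}\label{length}
The representation $\Theta/\varpi$ of $G^1$ has finite length.
\end{coro}

\begin{proof}
For a subrepresentation $Z$, let ${\rm rk}(Z)$ be the rank over $\Lambda/\varpi$ of the dual of $Z\cap Z^+$. It is monotone in $Z$, and bounded by the proof of Theorem \ref{adm}.

Suppose that $Z_1\subset Z_2$ have the same rank. Then $(Z_2\cap Z^+)/(Z_1\cap Z^+)$ is finite, so some $n(p^i)$ acts trivially on it. Each $v\in Z_2$ satisfies $t^kv\in Z^+$ for $k$ large. As in the proof of Theorem \ref{irr}, $G^+$ acts trivially on $Z_2/Z_1$.

An infinite strictly monotone chain of subrepresentations would thus give an infinite-dimensional subquotient on which $G^+$ acts trivially. The closure of $G^+$ is open in $G^1$, so this contradicts admissibility.
\end{proof}

For $\GL$ in characteristic $0$, the locally analytic vectors of $\Pi$ are known \cite{Co3}. We expect the same description on covers.

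\begin{conj}
In case {\rm(b)}, the quotient by $I(\tau)$ of the space of locally analytic vectors of $\Pi(\tau)$ is an irreducible locally analytic principal series of weight $-w-2$.
\end{conj}

\end{document}
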